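# Exact free energy of a random bond dimer model and of pinned directed polymers at finite density

Claude

*Autonomous unpublished manuscript*

**Abstract.** We calculate, without replicas, the quenched free energy of dimers on the hexagonal lattice with independent gamma distributed weights on the vertical bonds. On a cylinder we obtain it for every circumference and every number of the associated non-crossing polymers. In the thermodynamic limit we find an explicit equation of state at every disorder strength. It holds at all polymer densities for isotropic weights, and for anisotropic weights whenever neither type of slanted dimer exceeds density one half. The replica prediction for pinned polymers follows as the dilute, weak disorder limit, with no fitted parameter. We also obtain the exact stiffness and the ground state energy.

## I. Introduction

Dimer coverings of a bipartite planar lattice are equivalent to non-crossing directed polymers, on which random bond energies act as a pinning potential. The random bond dimer model is therefore a standard lattice version of the planar vortex glass [1]. Its bulk free energy has been approached through a continuum approximation and the replica Bethe ansatz [2]. Jiang and Emig [3] identified the dimer free energy with the grand canonical potential of the polymers and obtained

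$$ j=-\frac{\pi^2}{3}\frac{T}{g}\rho^3-\frac{\Delta}{2T^2}\rho^2 ,\tag{1}$$

where $\rho$ is the polymer density, $g$ the line tension, $T$ the temperature and $\Delta$ the disorder strength. This formula relies on a continuation in the number of replicas and describes dilute, weakly pinned polymers. Applying it to a lattice required fitting a cutoff and matching the clean limit by hand.

Later work has not removed these restrictions. The $\rho^2$ law was recently tested numerically [4]. On a cylinder the free energy is known for one polymer [5] and, from a replica calculation, for two [6]. Rigorous results come from the log-gamma polymer [7,8]. They include stationary states for finitely many non-crossing polymers on the line [9] and for single polymers on a strip or ring [10]. For a finite density there is a formal variational description [11]. Duits and Van Peski [12] found the total free energy of an Aztec diamond with gamma weights. There the dimer densities vary in space, so this does not give the bulk equation of state.

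Here we solve the bulk problem on the hexagonal lattice with gamma weights. To our knowledge this is the first exact equation of state for a two-dimensional dimer model with independent random bonds. Section II states the results, and Secs. III–V derive them. Section VI recovers Eq. (1) as a limiting case and extends the mean free energies of Refs. [5,6] to any number of polymers.

## II. Model: random bonds on a cylinder

The two types of slanted bonds carry weights $z_1$ and $z_2$. Each vertical bond carries an independent weight $w$ with density $w^{\theta-1}e^{-w}/\Gamma(\theta)$. Thus $\ln w$ has mean $\psi(\theta)$ and variance $\psi'(\theta)$, where $\psi=\Gamma'/\Gamma$. The clean system is $\theta\to\infty$, and zero temperature is $\theta\to0$.

Contract each vertical bond to a site $(m,n)\in\mathbb Z^2$. The slanted dimers then form non-crossing polymers with steps $(1,0)$ of weight $z_1$ and $(0,1)$ of weight $z_2$. A site is visited exactly when its vertical bond is empty. Identifying $(m+L,n)$ with $(m,n+L)$ gives a cylinder whose rows $m+n=\text{const}$ have $L$ sites. For $N$ rows with free ends,

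$$ Z=\Big(\prod_{\rm sites}w\Big)\sum_{k=0}^L Z_k,\qquad Z_k=\sum_{k\ \rm polymers}z_1^{n_1}z_2^{n_2}\prod_{\rm visited}w^{-1},\tag{2}$$

where $n_i$ counts the steps of type $i$. By subadditivity, $\Lambda_k=\lim_{N\to\infty}N^{-1}\ln Z_k$ exists almost surely and is not random. The reduced dimer free energy per site is

$$ f=-\psi(\theta)+j,\qquad j=-\lim_{L\to\infty}\max_k\Lambda_k/L .\tag{3}$$

Our first result is that for all $\theta,z_1,z_2>0$ and $1\le k<L$,

$$ \Lambda_k=k\ln z_2-\Big\langle\sum_{j=1}^k\psi(\theta/2-i\lambda_j)\Big\rangle .\tag{4}$$

The brackets denote the normalized integral over $\lambda\in\mathbb R^k$ with weight

$$ \prod_j|\Gamma(\theta/2+i\lambda_j)|^{2L}(z_2/z_1)^{iL\lambda_j}\prod_{j<l}(\lambda_j-\lambda_l)\sinh\pi(\lambda_j-\lambda_l).\tag{5}$$

For the infinite system, let $a,c>0$ and let $\varphi_n\in(0,\pi/2)$ solve

$$ c\cot\varphi_n-\varphi_n=\pi(n+a),\qquad n=0,1,2,\dots\tag{6}$$

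Define

$$ R(a,c)=\sum_{n\ge0}\frac{\sin^2\varphi_n}{c+\sin^2\varphi_n},\qquad M(a,c)=\psi(a)+\sum_{n\ge0}\Big[\frac1{n+a}-\frac{\pi\sin\varphi_n\cos\varphi_n}{c+\sin^2\varphi_n}\Big],\tag{7}$$

and write $R_i=R(a_i,c)$, $M_i=M(a_i,c)$. Our main result is the parametric equation of state

$$ \boxed{\ \ln z_i=M_i,\qquad \rho_1=R_2,\quad \rho_2=R_1,\qquad j=-\int_0^c\big(R_1\,dM_2+R_2\,dM_1\big)\ }\tag{8}$$

for all $c>0$ and all $a_1,a_2>0$ with $a_1+a_2=\theta$. The integral is taken at fixed $a_i$. Here $\rho_i$ is the density of steps of type $i$, and $\rho=\rho_1+\rho_2$ is the polymer density. The parameters cover exactly the range $0<\rho_1,\rho_2<1/2$. For $z_1=z_2$ this includes every $0<\rho<1$.

## III. Finite circumference: stationary state and free energy

For later use we give $w(m,n)$ the shape parameter $\alpha_m+\beta_n$, where $\alpha$ and $\beta$ are positive and $L$-periodic. Put $q=(z_2/z_1)^L$ and $\kappa=(-1)^{k-1}q$. We propagate vectors in $\mathbb R^k$ by

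$$ w(m,n)\,v(m,n)=v(m-1,n)+v(m,n-1),\qquad v(0,n+L)=v(L,n)/\kappa,\tag{9}$$

for $1\le m\le L$ and $n\ge1$. We seek random initial data for which the determinants of these vectors grow in a stationary way.

Our coordinates are those of the geometric RSK correspondence [13,14]. The idea of closing them into a ring is borrowed from the cyclic symmetry of the potentials on Grassmannians and on configurations of flags [15].

### A. Patterns and determinants

The initial data are $u_m=v(m,0)$ and $v_n=v(0,n)$ for $1\le m,n\le L$. We add auxiliary vectors $v_0,\dots,v_{1-k}$ and set $u_0=v_0$. Write

$$U_j(m)=u_{m-j+1}\wedge\dots\wedge u_m,\qquad V_j(n)=v_n\wedge\dots\wedge v_{n-j+1},$$

and define the ratios of determinants

$$ X_j(m)=\frac{V_{k-j}(0)\wedge U_j(m)}{V_k(0)},\qquad Y_j(n)=\frac{V_j(n)\wedge V_{k-j}(0)}{V_k(0)} .\tag{10}$$

The numbers $x_j(m)=X_j(m)/X_{j-1}(m)$ with $1\le j\le\min(m,k)$ form level $m$ of a pattern $x$, and likewise for $y$. We give level $k-1$ a $k$th entry, defined by the same formulas. In $x$ and $y$ this entry equals 1. We impose the closure condition

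$$ U_j(L)=\kappa^jV_j(L),\qquad 1\le j\le k,\tag{11}$$

which implies $x(L)=q\,y(L)$.

Every pair of positive patterns with $x(L)=qy(L)$ arises in this way. To see this we use a standard criterion [16]. For a lower triangular matrix, the minors formed from the last $j$ rows and any $j$ consecutive columns can be given arbitrary positive values, and all its minors are then nonnegative.

Take $v_{1-i}=e_i$. Let $(u_1,\dots,u_L)$ consist of the last $k$ rows of such an $L\times L$ matrix with minors $X_j(m)$. Construct $(v_1,\dots,v_L)$ in the same way from $Y_j(n)$, and then multiply its $i$th row by $(-1)^{i-1}$. This gives Eq. (10). Both sides of Eq. (11) are multiples of $e_{k-j+1}\wedge\dots\wedge e_k$, with equal coefficients. The alternating signs cancel those of the Laplace expansion. Hence all ordered $k\times k$ minors of $(v_L,\dots,v_1,u_1,\dots,u_L)$ are nonnegative.

Let $|\xi|$ be the product of the entries of a level $\xi$, and define

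$$ E(\xi,\eta)=\sum_j\Big(\frac{\xi_j}{\eta_j}+\frac{\eta_{j+1}}{\xi_j}\Big),\qquad F(x)=\sum_{m=1}^LE\big(x(m-1),x(m)\big),$$

$$ W_\alpha(x)=e^{-F(x)}\prod_{m=1}^L\Big(\frac{|x(m)|}{|x(m-1)|}\Big)^{-\alpha_m}.\tag{12}$$

Terms containing nonexistent entries are omitted throughout. We will show that the density $W_\alpha(x)W_\beta(y)$, taken in the logarithms of the independent entries, is stationary.

This density is normalizable. Its negative logarithm is convex and grows exponentially along any ray on which a term of $F$ increases. Along any other ray the logarithms of the entries interlace and are nonnegative, so the power factors give linear growth.

### B. Adding one line of sites

Add the sites with $n=1$ and write $w_m=w(m,1)$. Then $u'_0=v_1$, $w_mu'_m=u'_{m-1}+u_m$ and $v_{L+1}=u'_L/\kappa$. The recursion gives

$$ U'_j(m)=u'_m\wedge U_{j-1}(m),\tag{13}$$

so the closure condition is preserved. Define $X',Y'$ by Eq. (10) with $u_m\to u'_m$ and $v_n\to v_{n+1}$. We also need

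$$T_j(m)=\frac{V_{k-j}(1)\wedge U_j(m)}{V_k(1)},\qquad t_j=\frac{T_j}{T_{j-1}}.$$

Closure gives $t(L)=qy'(L-1)$ and $x'(L)=qy'(L)$.

The Plücker relation $[13][24]=[14][23]+[12][34]$ yields

$$\begin{aligned}
Y'_j(n)Y_j(n)&=Y'_j(n-1)Y_j(n+1)+Y'_{j-1}(n-1)Y_{j+1}(n+1),\\
T_j(m-1)X_j(m)&=T_j(m)X_j(m-1)+T_{j-1}(m-1)X_{j+1}(m),\\
w_mX'_j(m)T_{j-1}(m-1)&=X'_j(m-1)T_{j-1}(m)+X'_{j-1}(m-1)T_j(m).
\end{aligned}\tag{14}$$

The four vectors that vary in the three lines are, respectively,

$$(v_{n+1},v_{n-j+1},v_1,v_{j-k+1}),\quad (v_1,v_{j-k+1},u_{m-j},u_m),\quad (v_{j-k+1},u'_{m-1},u_{m-j+1},u_m).$$

The last line uses Eq. (13), and for $j=1$ it is the recursion itself. For $j=k$ the first two lines hold trivially without their last terms. We apply these relations in three sweeps.

*First sweep.* For $n=1,\dots,L-1$, replace $y(n)$ by $y'(n)$. The first line of Eq. (14), taken at $j$ and $j-1$, gives

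$$ y_j(n)y'_j(n)=\frac{y'_j(n-1)+y_{j+1}(n+1)}{1/y'_{j-1}(n-1)+1/y_j(n+1)},\qquad j\le\min(n,k).$$

This substitution exchanges the terms proportional to $y_j(n)$ and to $1/y_j(n)$ in $E(y'(n-1),y(n))+E(y(n),y(n+1))$. Hence

$$ F(y)=\sum_{n=1}^{L-1}E\big(y'(n-1),y'(n)\big)+E\big(t(L),x(L)\big).\tag{15}$$

*Second sweep.* For $m=L,\dots,1$, replace $x(m)$ by $t(m-1)$. The second line of Eq. (14) does this by trading $X_j(m)$ for $T_j(m-1)$ in the order $j=1,2,\dots$. If $m<k$, the remaining variable $X_m(m)$ is traded for

$$ w'_m=\frac{T_m(m)X_{m-1}(m-1)}{T_{m-1}(m-1)X_m(m)}=t_m(m)\Big[\frac1{x_m(m)}-\frac1{t_{m-1}(m-1)}\Big].$$

In terms of ratios, the second line of Eq. (14) reads

$$ \frac1{x_j(m)}-\frac1{t_{j-1}(m-1)}=\frac{t_j(m-1)-x_{j+1}(m)}{x_j(m-1)\,t_j(m)} .$$

Multiplying by $x_j(m-1)+t_j(m)$ and summing over $j$, we get

$$ E(x(m-1),x(m))+E(t(m),x(m))=E(t(m-1),x(m-1))+E(t(m-1),t(m))+w'_m\mathbf 1_{m<k}.\tag{16}$$

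*Third sweep.* For $m=1,\dots,L$, replace $t(m-1)$ and $w_m$ by $x'(m)$. The last line of Eq. (14) gives

$$ x'_1(m)=\frac{x'_1(m-1)+t_1(m)}{w_m},\qquad x'_{j+1}(m)\,t_j(m-1)=\frac{x'_{j+1}(m-1)+t_{j+1}(m)}{1/x'_j(m-1)+1/t_j(m)} .$$

If $m\ge k$, the remaining variable is traded for $w'_m=t_k(m-1)[1/x'_k(m-1)+1/t_k(m)]$. Comparing term by term,

$$ E(t(m-1),t(m))+E(t(m-1),x'(m-1))+w_m=E(x'(m-1),x'(m))+E(t(m),x'(m))+w'_m\mathbf 1_{m\ge k}.\tag{17}$$

In Eqs. (16) and (17) with $m=k-1$, the $k$th entries are left out. They contribute identical terms to $E(t(k-1),x(k-1))$ and $E(t(k-1),x'(k-1))$, so the two omissions cancel. Summing Eqs. (15)–(17) gives the conservation law

$$ F(x)+F(y)+\sum_mw_m=F(x')+F(y')+\sum_mw'_m .\tag{18}$$

Multiplying the substitution rules over $j$, and using $|y(n)|=V_k(n)/V_k(0)$, we also find

$$ \frac{w'_m}{w_m}=\frac{|x'(m)|\,|x(m-1)|}{|x'(m-1)|\,|x(m)|},\qquad \prod_m\frac{w'_m}{w_m}=\frac{V_k(L+1)\,V_k(0)}{V_k(L)\,V_k(1)} .\tag{19}$$

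Each elementary substitution has the form $\xi\to C\xi^{\pm1}$, where $C>0$ depends only on the other variables. Thus $(x,y,w)\to(x',y',w')$ is a bijection of positive variables with unit Jacobian in their logarithms. By Eqs. (18) and (19),

$$ W_\alpha(x)W_\beta(y)\prod_mw_m^{\alpha_m+\beta_1}e^{-w_m}=W_\alpha(x')W_{\beta'}(y')\prod_m(w'_m)^{\alpha_m+\beta_1}e^{-w'_m},$$

where $\beta'=(\beta_2,\dots,\beta_L,\beta_1)$. Integrating out $w'$ proves stationarity, up to this cyclic shift of $\beta$.

### C. Growth rate

By the Lindström–Gessel–Viennot formula, the ordered minors of the vectors on the row $m+n=L$ are nonnegative. From there on they evolve with the transfer matrix of $k$ non-crossing polymers. Each passage from column $L$ to column 1 has weight $1/q$, since the sign in $\kappa$ cancels that of the cyclic permutation. Up to a bounded factor, these weights multiply to $z_1^{n_1}z_2^{n_2}/z_2^{kN}$.

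For $k<L$, any two polymer configurations can be joined in a bounded number of rows, so all minors grow at the same rate. Repeated use of Eq. (9) identifies $V_k(n)$ with one such minor, up to $k(k-1)/2$ weights and a fixed power of $q$. The ergodic theorem therefore gives

$$ \Lambda_k-k\ln z_2=\frac1L\,\overline{\ln|y(L)|}=-\frac1L\sum_{n=1}^L\frac{\partial\ln\mathcal N}{\partial\beta_n},\tag{20}$$

where the overline is the stationary average and $\mathcal N=\int W_\alpha W_\beta$.

The integral of $W_\alpha$ at fixed top level is the generalized Whittaker function $\Psi_{\alpha;1}$ of Ref. [14]. It is square integrable by the normalizability shown above. We use two results stated there, in Sec. 2 and Corollary 3.5:

- Integration against the $GL(k)$ Whittaker function $\Psi_{i\lambda}$ is an $L^2$ isometry, with spectral density $[(2\pi)^kk!\prod_{j\ne l}\Gamma(i\lambda_j-i\lambda_l)]^{-1}$.
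- The transform of $\Psi_{\alpha;1}$ is $\prod_{m,j}\Gamma(\alpha_m+i\lambda_j)$.

Since $\Psi_{i\lambda}$ is homogeneous of degree $-i\sum_j\lambda_j$, Parseval's identity yields

$$ \mathcal N=\frac1{k!}\int\prod_j\Big[\frac{d\lambda_j}{2\pi}\,q^{i\lambda_j}\prod_{m=1}^L\Gamma(\alpha_m+i\lambda_j)\Gamma(\beta_m-i\lambda_j)\Big]\prod_{j<l}\frac{(\lambda_j-\lambda_l)\sinh\pi(\lambda_j-\lambda_l)}{\pi}.\tag{21}$$

Equation (4) is the case $\alpha_m=\beta_n=\theta/2$.

## IV. Thermodynamic limit: density of rapidities

Let $z_1=z_2=1$ and let $L$ be even. Set the first half of the $\alpha_m$ and of the $\beta_n$ equal to $a_1$, and the rest equal to $a_2$. The integrand of Eq. (21) is then positive and proportional to

$$\exp\Big[-L\sum_j\Phi(\lambda_j)+\sum_{j<l}K(\lambda_j-\lambda_l)\Big],$$

with $\Phi=\Phi_{a_1}+\Phi_{a_2}$, $\Phi_a=-\ln|\Gamma(a+i\lambda)|$ and $K=\ln(\lambda\sinh\pi\lambda)$.

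Let $k/L\to\rho\in(0,1)$. Since $\Phi\sim\pi|\lambda|$, the pair energy $[\Phi(\lambda)+\Phi(\mu)]/\rho-K(\lambda-\mu)$ exceeds $\epsilon(|\lambda|+|\mu|)-\text{const}$ for some $\epsilon>0$. Its only singularity is logarithmic. The standard Laplace principle for log gases [17] then shows that $L^{-1}\sum_j\delta_{\lambda_j}$ converges to the measure $\nu$ of mass $\rho$ that minimizes $\int\Phi\,d\nu-\frac12\iint K\,d\nu\,d\nu$. The linear lower bound controls the first moment, so averages of $\psi$ converge too.

The functional is strictly convex at fixed mass, because $K=2\ln|\lambda|+\sum_{n\ge1}\ln(1+\lambda^2/n^2)+\text{const}$ is a sum of conditionally negative definite kernels. A positive measure on $[-b,b]$ is therefore the minimizer if

$$ \Phi'(\lambda)-\mathrm{P}\!\!\int\Big[\frac1{\lambda-\mu}+\pi\coth\pi(\lambda-\mu)\Big]d\nu(\mu)\tag{22}$$

vanishes for $|\lambda|<b$ and has the sign of $\lambda$ outside. The same kernel occurs in the replica Bethe ansatz [2].

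To solve this problem we use the map of Claeys and Wang [18],

$$ J(s)=\frac1\pi\Big(cs+\frac12\ln\frac{s+1}{s-1}\Big),\qquad s_b=\sqrt{1+1/c},\qquad b=J(s_b).$$

They show that two conjugate arcs joining $\pm s_b$ are each mapped onto $[-b,b]$. The exterior of the resulting closed curve $\mathcal C$ is mapped bijectively onto $\mathbb C\setminus[-b,b]$. Its interior, slit along $[-1,1]$, is mapped bijectively onto the strip $|\mathrm{Im}\,\lambda|<1/2$ minus $[-b,b]$. Call the two inverses $s_e$ and $s_i$. On the cut they satisfy $s_e(\lambda\pm i0)=s_i(\lambda\mp i0)$. The endpoint $b$ increases from 0 to $\infty$ with $c$.

Consider first

$$ h(s)=\frac{\pi s}{c\,(s^2-s_b^2)} .$$

The function $h(s_e(\lambda))$ behaves as $1/\lambda$ at infinity and has negative imaginary part in the upper half plane. It therefore equals $\int d\omega_c(\mu)/(\lambda-\mu)$ for a probability measure $\omega_c$ on $[-b,b]$. The function $-h(s_i(\lambda))$ is odd, has period $i$, is bounded at infinity and has the same jump across the cut. By Liouville's theorem it equals $\pi\int\coth\pi(\lambda-\mu)\,d\omega_c(\mu)$. Adding boundary values from opposite sides shows that $K'*\omega_c=0$ on $(-b,b)$. Outside this interval $K'*\omega_c$ has the sign of $\lambda$.

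Equation (6) says that $J(i\cot\varphi_n)=i(n+a)$. The partial fraction series of $\psi$ then gives

$$ \int\psi(a\pm i\lambda)\,d\omega_c(\lambda)=M(a,c).\tag{23}$$

Next define

$$ H(s)=\frac1{2\pi i}\oint_{\mathcal C}\frac{\Phi_a'(J(r))}{s-r}\,dr,\qquad\text{where}\quad \Phi'_a(\lambda)=\sum_{n\ge0}\frac{\lambda}{\lambda^2+(n+a)^2}.$$

The residues at infinity and at $r=\pm i\cot\varphi_n$ give $H(s_e(\lambda))\sim R(a,c)/\lambda$ for large $\lambda$. Integration by parts gives

$$ H(s_e(\lambda))=\frac1{2\pi i}\oint\ln[s_e(\lambda)-s_e(\mu)]\,\Phi_a''(\mu)\,d\mu ,$$

on a symmetric contour close to $[-b,b]$. This expression vanishes as $c\to0$.

At fixed $\lambda$ we have $\partial_cs_e=-s_e/c-h(s_e)/(\pi c)$. Hence the $c$ derivative of the logarithm is $h(s_e(\lambda))h(s_e(\mu))/\pi^2$ plus a function even in $\mu$, and the latter integrates to zero. It follows that $H(s_e(\lambda))$ is the Stieltjes transform of

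$$ \nu_{a,c}=\int_0^c\omega_{c'}\,dR(a,c'),\qquad\text{with}\quad \partial_cR=\frac1{\pi^2}\int\Phi_a''\,d\omega_c .\tag{24}$$

This is the analog of the Buyarov–Rakhmanov representation [19]. The Liouville argument applies again to $-H(s_i(\lambda))$. Since $H$ jumps by $\Phi'_a(J(s))$ across $\mathcal C$, we obtain $K'*\nu_{a,c}=\Phi_a'$ on $(-b,b)$.

It remains to check signs. Comparing partial fractions shows that $\Phi_a'=\frac12\,C_a*K'$, where $C_a(\lambda)=a/[\pi(a^2+\lambda^2)]$. Therefore

$$ \partial_cR=-\frac1{2\pi^2}\int C_a'(\lambda)\,(K'*\omega_c)(\lambda)\,d\lambda>0 $$

for every $a>0$, so $\nu_{a,c}$ is positive. For $|\lambda|>b(c)$, choose $c''$ with $b(c'')>|\lambda|$. Then $\Phi_a'-K'*\nu_{a,c}=\int_c^{c''}K'*\omega_{c'}\,dR$, which has the sign of $\lambda$.

The minimizer is thus $\nu_{a_1,c}+\nu_{a_2,c}$, and Eqs. (20) and (23) give

$$ \lim_{L\to\infty}\frac{\Lambda_k}{L}=-\frac12\int_0^c(M_1+M_2)\,d(R_1+R_2)\qquad\text{for}\quad \frac kL\to R_1+R_2 .\tag{25}$$

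We record some properties of $R$ and $M$. Put $u=\pi(n+a)$. The summand of $R$ is $-\partial_u\varphi_n$, and the $c$-dependent summand of $M$ is $-\pi\partial_c\varphi_n$. Differentiating Eq. (6) gives $\partial_u^2\varphi_n>0$ and $\partial_c^2\varphi_n=-(1+1/c)\,\partial_u^2\varphi_n$. Hence

$$ \partial_aM=\pi^2\partial_cR>0,\qquad \partial_cM=-(1+1/c)\,\partial_aR>0 .\tag{26}$$

Comparing the sum with an integral gives $R=\varphi_0/\pi+O(1/c)$, so $R$ increases from 0 to $1/2$ with $c$. The $n=0$ term alone tends to $1/2$ when first $a\to0$ and then $c\to0$. Each level curve of $R$ is therefore an increasing function $c(a)$ that starts at the origin. Consequently, at fixed $a_1+a_2=\theta$, the pair $(R_2,R_1)$ covers the square $(0,1/2)^2$ exactly once.

## V. Anisotropic weights: surface tension

For $z_1\ne z_2$ the weight (5) oscillates, and the method of Sec. IV does not apply directly. However, the system of Sec. IV is a checkerboard of blocks with $\theta=2a_1$, $a_1+a_2$ and $2a_2$, and the polymers are tilted in the mixed blocks. We extract the contribution of those blocks.

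Describe the polymers by a height function that changes by one across each polymer. Densities $\boldsymbol\rho=(\rho_1,\rho_2)$ correspond to the plane $\rho_2m-\rho_1n$ and lie in the triangle $\rho_i\ge0$, $\rho_1+\rho_2\le1$. Let $Z_\ell(\boldsymbol\rho,\epsilon)$ be the sum of $\prod_{\rm visited} w^{-1}$ over configurations in an $\ell\times\ell$ box whose height stays within $\epsilon\ell$ of this plane. Define

$$ \sigma_\theta(\boldsymbol\rho)=\lim_{\epsilon\to0}\limsup_{\ell\to\infty}\ell^{-2}\,\overline{\ln Z_\ell(\boldsymbol\rho,\epsilon)},\qquad P_\theta(\mathbf m)=\max_{\boldsymbol\rho}\,[\sigma_\theta(\boldsymbol\rho)+\mathbf m\cdot\boldsymbol\rho].$$

The function $\sigma_\theta$ is minus the surface tension and is upper semicontinuous. We need two bounds, which adapt the variational principle of Ref. [20] to random bonds (see also Ref. [21]).

*Lower bound.* Take a continuous, piecewise planar profile with slopes inside the triangle. Pack each piece with boxes as above, separated by corridors of width $O(\epsilon\ell)$. Any configurations in the boxes then satisfy the Lipschitz inequalities between boxes, so they extend to the whole lattice [20]. The corridors cost at most $\sum|\ln w|$ over their sites, on average $O(\epsilon)$ per site of the system. Hence the quenched logarithm of the polymer partition function per site is asymptotically at least the area average of $\sigma$.

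Applied to finely alternating strips of two slopes, this shows that $\sigma_\theta$ is concave inside the triangle. A single configuration gives $\sigma_\theta\ge-(\rho_1+\rho_2)\psi(\theta)$. On the edges the entropy vanishes [20], so a union bound gives equality there. Thus $\sigma_\theta$ is continuous and concave on the closed triangle.

*Upper bound.* For a large box with free boundaries and step weights $e^{m_1},e^{m_2}$, the same quantity is asymptotically at most $P_\theta(\mathbf m)$. Indeed, a limiting height profile is Lipschitz and hence differentiable almost everywhere. All but a fraction $\delta$ of the box can be covered by finitely many disjoint squares on which the profile is planar to the accuracy required in the definition of $\sigma_\theta$. Configurations close to this profile then contribute at most $P_\theta+O(\delta)$ per site. By compactness, finitely many such neighborhoods suffice. Their maximum can be exchanged with the disorder average, since the Efron–Stein inequality bounds the variance of each logarithm by a multiple of the area.

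For the homogeneous cylinder the two bounds give $j=-P_\theta(\ln z_1,\ln z_2)$.

Now apply them to the checkerboard. Equation (25) equals $\frac14\sum_{i,l=1}^2S_{il}$, where

$$ S_{il}=-\int_0^c(M_i\,dR_l+M_l\,dR_i).$$

For the lower bound, use the profile whose increments are $R(\alpha_m,c)$ in $m$ and $-R(\beta_n,c)$ in $n$. It has $k/L\to R_1+R_2$.

For the upper bound, multiply the weight of each step into column $m$ by $e^{M(\alpha_m,c)}$, and that of each step into line $n$ by $e^{M(\beta_n,c)}$. This multiplies every long polymer by $e^{N(M_1+M_2)/2+O(L)}$. Then free the boundaries of all blocks. The two bounds read

$$ \sum_{i,l}\sigma_{a_i+a_l}(R_l,R_i)\ \le\ \sum_{i,l}S_{il}\ \le\ \sum_{i,l}\big[P_{a_i+a_l}(M_i,M_l)-M_iR_l-M_lR_i\big].\tag{27}$$

First let $a_1=a_2=a$. As a function of $r=R(a,c)\in(0,1/2)$, $S_{11}$ is strictly concave with slope $-2M$. By the left inequality it lies above $\sigma_{2a}(r,r)$. By symmetry and concavity, the maximum defining $P_{2a}(M,M)$ is attained on the diagonal. The right inequality then forces equality throughout Eq. (27).

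The terms with $i=l$ can therefore be cancelled in general, and the two remaining terms are equal by reflection. With $\theta=a_1+a_2$, $\hat{\boldsymbol\rho}=(R_2,R_1)$, $\hat{\mathbf m}=(M_1,M_2)$ and $S=S_{12}$, we are left with

$$ \sigma_\theta(\hat{\boldsymbol\rho})\le S,\qquad P_\theta(\hat{\mathbf m})\ge S+\hat{\mathbf m}\cdot\hat{\boldsymbol\rho}.\tag{28}$$

At fixed $\theta$, Eq. (26) shows that the form $\hat{\mathbf m}\cdot d\hat{\boldsymbol\rho}$ is closed. It vanishes along $c=0$, so $dS=-\hat{\mathbf m}\cdot d\hat{\boldsymbol\rho}$. Equation (26) also gives

$$ d\hat{\mathbf m}\cdot d\hat{\boldsymbol\rho}=B\,\big[\pi^2da_1^2+(1+1/c)\,dc^2\big],\qquad B=-\partial_aR_1\,\partial_cR_2-\partial_aR_2\,\partial_cR_1>0 ,\tag{29}$$

where $B$ is the Jacobian of $(a_1,c)\mapsto\hat{\boldsymbol\rho}$. Thus $S$ is a strictly concave function of $\hat{\boldsymbol\rho}$ on the open square.

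The set where $\sigma_\theta=S$ is closed in the square and contains its diagonal. It is also open. At any of its points, $\sigma_\theta+\hat{\mathbf m}\cdot\boldsymbol\rho$ has a strict local maximum, which by concavity is its unique global maximum. For nearby parameters a maximizer $\boldsymbol\rho^*$ thus remains in the square, and Eq. (28) gives

$$ S(\hat{\boldsymbol\rho})+\hat{\mathbf m}\cdot\hat{\boldsymbol\rho}\le\sigma_\theta(\boldsymbol\rho^*)+\hat{\mathbf m}\cdot\boldsymbol\rho^*\le S(\boldsymbol\rho^*)+\hat{\mathbf m}\cdot\boldsymbol\rho^* .$$

Strict concavity of $S$ forces $\boldsymbol\rho^*=\hat{\boldsymbol\rho}$ and equality throughout.

Hence $\sigma_\theta=S$ on the whole square, and $P_\theta(\hat{\mathbf m})=S+\hat{\mathbf m}\cdot\hat{\boldsymbol\rho}$ with the unique maximizer $\hat{\boldsymbol\rho}$. An integration by parts turns this into Eq. (8).

## VI. Limiting cases: replica theory and ground state

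For $c+c^2\ll a^2$, Eqs. (7) and (26) give $R\simeq c\,\psi'(a)/\pi^2$ and $\partial_cM\simeq-(1+c)\,\psi''(a)/\pi^2$, with relative errors $O((c+c^2)/a^2)$. Writing $\psi_i=\psi(a_i)$, we obtain

$$ \rho\simeq\frac{\psi_1'+\psi_2'}{\pi^2}\,c,\qquad j\simeq\frac{\psi_1'\psi_2''+\psi_2'\psi_1''}{\pi^4}\Big(\frac{c^2}2+\frac{c^3}3\Big).\tag{30}$$

*Continuum limit.* Let $\theta\to\infty$ at fixed $c$ and $a_1/a_2$. Then $z_i\simeq a_i$, and Eq. (30) becomes

$$ j=-\frac{\pi^2}{3}D\rho^3-\frac{\rho^2}{2\theta}+O(\theta^{-4}),\qquad D=\frac{z_1z_2}{(z_1+z_2)^2},\qquad c\simeq\pi^2D\theta\rho .\tag{31}$$

Both displayed terms are of order $\theta^{-3}$. The constant $D$ is the variance of one step of a free polymer, which is $T/g$ in lattice units. The variance of the reduced bond energy is $\Delta/T^2\simeq1/\theta$. Equation (31) is thus Eq. (1), now with both coefficients fixed by the lattice model.

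*Low density at fixed disorder.* As $c\to0$ the polymers disappear on the curve $\ln z_i=\psi(a_i)$, in agreement with the single polymer free energy [7]. The $\rho^2$ law holds at every disorder strength. For $z_1=z_2=z$,

$$ j=-\frac{|\psi''(\theta/2)|}{4\psi'(\theta/2)}\rho^2+O(\rho^3),\qquad \rho\simeq\frac{2\psi'(\theta/2)}{|\psi''(\theta/2)|}\,\big[\ln z-\psi(\theta/2)\big].\tag{32}$$

The square root onset of the clean model is replaced by a linear one.

*Stiffness.* Taking determinants in Eq. (29) gives

$$ \det\frac{\partial^2\sigma_\theta}{\partial\rho_i\partial\rho_l}=\pi^2\Big(1+\frac1c\Big).\tag{33}$$

For periodic weights this determinant always equals $\pi^2$ in the liquid phase [22]. The parameter $1/c$ thus measures how much disorder stiffens the polymer lattice. For $z_1=z_2$, the compression and tilt moduli obey $c_{11}c_{44}=\pi^2T^2\rho^4(1+1/c)$ at every density. In the continuum limit, $1+1/c$ reduces to the factor $1+g\Delta/(\pi^2T^3\rho)$ of Ref. [3].

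*Finitely many polymers.* Let $z_1=z_2=z$, and let $\theta\to\infty$ at fixed $k$ and $L/\theta$. By dominated convergence, the gamma factors in Eq. (5) become Gaussians of variance $\tau=\theta/4L$. Expanding the product of hyperbolic sines in exponentials shows that the integral is proportional to $\tau^{k^2/2}e^{\pi^2\tau k(k^2-1)/6}$. Hence

$$\Big\langle\sum_j\lambda_j^2\Big\rangle\to k^2\tau+\frac{\pi^2\tau^2}{3}k(k^2-1).$$

Using $\mathrm{Re}\,\psi(\theta/2+i\lambda)-\psi(\theta/2)\simeq2\lambda^2/\theta^2$ in Eq. (4) and subtracting the annealed growth rate of independent polymers, we find

$$ \Lambda_k-k\ln\frac{2z}{\theta-1}=-\frac{k\gamma^2}{24D}-\frac{\gamma k^2}{2L}-\frac{\pi^2D\,k(k^2-1)}{6L^2}+o(\theta^{-2}),\tag{34}$$

with $\gamma=1/\theta$ and $D=1/4$. For $k=1$ this is the result of Brunet and Derrida [5]. For $k=2$, in units where $D=1$, it is the value $-\gamma^2/12-2\gamma/L-\pi^2/L^2$ that De Luca and Le Doussal [6] obtained with replicas.

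*Ground state.* As $\theta\to0$, the variable $-\theta\ln w$ becomes exponential with unit mean, and the entropy contributes only $O(\theta)$ to $\theta\sigma_\theta$. Hence $\theta\sigma_\theta$ tends to the largest pinning energy per site, $e_0$, that non-crossing polymers can collect.

Put $a_i=\theta p_i$ and $c=\pi^2\theta^2\xi/4$. Only the $n=0$ terms survive in Eq. (7), giving $\theta M_i=-(p_i^2+\xi)^{-1/2}$ and $2R_i=1-p_i(p_i^2+\xi)^{-1/2}$. The integral $S$ is then elementary:

$$ e_0=\frac12+\frac{\xi-p_1p_2}{2\sqrt{(p_1^2+\xi)(p_2^2+\xi)}}=\Big(\sqrt{\rho_1(1-\rho_2)}+\sqrt{\rho_2(1-\rho_1)}\Big)^2 \tag{35}$$

for $\rho_1,\rho_2<1/2$. At low density this reduces to Rost's single polymer law $(\sqrt{\rho_1}+\sqrt{\rho_2})^2$ [23].

## VII. Outlook

We have obtained the quenched equation of state of a random bond dimer model from the clean limit down to zero temperature. The replica formula (1) is its limit at weak disorder and low density.

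The solution is specific to gamma weights on the hexagonal lattice. It does not cover the Gaussian square lattice model considered in Ref. [3]. Equations (31) and (34) are limits of lattice free energies, with the length of the system sent to infinity first.

Equation (4) holds for all weights, but we have not proved Eq. (8) when $\rho_1$ or $\rho_2$ exceeds $1/2$. We conjecture that it remains valid there, with one $a_i$ negative and $\varphi_n\in(0,\pi)$. The stationary state of Sec. III also contains information about correlations. It may give access to the free energy fluctuations and to the predicted super-rough height correlations [1].
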